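\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\G}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\CAT}{\operatorname{CAT}}


\begin{document}

\title{Non-Positive Curvature and Injective Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every injective metric space is often convex in the sense of
Kleiner, that is, it carries a convex, consistent and reversible geodesic
bicombing. No compactness or dimension hypothesis is needed. Moreover, a
family of geodesics in an arbitrary metric space extends to such a bicombing
of the injective hull whenever it satisfies the evident necessary condition.
An injective space has either exactly one such bicombing or at least
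continuum many.
\end{abstract}

\maketitle

\section{Introduction}

A metric space $X$ is called \emph{often convex} if one can choose, for all
$x,y\in X$, a geodesic $\gamma_{xy}:[0,1]\to X$ from $x$ to $y$ in such a way
that all the functions
\begin{equation}\label{eq-convex}
(s,t)\;\mapsto\;|\gamma_{xy}(s)\,\gamma_{x'y'}(t)|
\end{equation}
are convex on $[0,1]^2$. We call such a choice $\gamma$ a \emph{convex
bicombing}. In the terminology of \cite{DL}, this means that $\gamma$ is
convex, consistent and reversible.

Kleiner \cite{Kl} introduced this condition as a version of Busemann
convexity which survives the passage to limits. Foertsch, Lytchak and
Schroeder \cite{FLS} showed that it differs from Alexandrov's condition
exactly by the Ptolemy inequality: a space is $\CAT(0)$ if and only if it is
often convex and Ptolemy. One would like to know how far the class of often
convex spaces extends beyond the Ptolemy spaces.

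The natural candidates are the injective spaces, i.e.\ the absolute
$1$-Lipschitz retracts. Every metric space $X$ lies in a smallest injective
space, its injective hull $E(X)$ (see \cite{Is}). Every injective space has a
\emph{conical} bicombing (see \cite{La}), i.e.\ a choice of geodesics
$\sigma_{xy}$ with
\begin{equation}\label{eq-conical}
|\sigma_{xy}(t)\,\sigma_{x'y'}(t)|\;\le\;(1-t)\,|xx'|\;+\;t\,|yy'| .
\end{equation}
With these examples in mind, Descombes and Lang \cite{DL} asked whether a
conical bicombing can be improved to a convex one. They did this for proper
spaces whose bounded subsets have finite combinatorial dimension. For general
proper spaces, Basso \cite{Bas} found a consistent bicombing for which
(\ref{eq-convex}) is convex along the diagonal whenever $|xy|=|x'y'|$. We
answer the question for all injective spaces, proper or not.

\begin{Thm}\label{theo-main}
Every injective metric space is often convex.
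\end{Thm}

One may even prescribe a part of the bicombing. Call two geodesics
$\alpha,\beta$ \emph{compatible} if $(s,t)\mapsto|\alpha(s)\beta(t)|$ is
convex on $[0,1]^2$. Following \cite{DL}, call a geodesic \emph{straight} if
the distance function to every point is convex along it. A \emph{convex
family} is a set of pairwise compatible straight geodesics. Any set of
geodesics taken from a convex bicombing is a convex family. This turns out to
be the only restriction.

\begin{Thm}\label{theo-extension}
Let $\G$ be a convex family in an arbitrary metric space $X$. Then $E(X)$
carries a convex bicombing $\gamma$ with $\gamma_{\alpha(0)\alpha(1)}=\alpha$
for all $\alpha\in\G$.
\end{Thm}

In particular, every convex bicombing on $X$ extends to one on $E(X)$. For
conical bicombings the corresponding statement is due to Basso \cite{Bas}.
Since a single straight geodesic forms a convex family, we can also decide
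when the bicombing is unique.

\begin{Thm}\label{theo-unique}
Let $X$ be injective. For all $x,y\in X$, the straight geodesics from $x$ to
$y$ form a non-empty injective space with respect to the supremum metric. If
this space is always a point, then $X$ has exactly one convex bicombing.
Otherwise $X$ has at least $2^{\aleph_0}$ convex bicombings.
\end{Thm}

Both cases occur. The first includes the injective spaces of finite
combinatorial dimension (see \cite{DL}). For the second, take a geodesic
Ptolemy space which is not uniquely geodesic, as constructed in \cite{FLS}.
All of its geodesics are straight, so its injective hull has continuum many
convex bicombings. A compact example is the injective hull of the bigon
described in \cite[Section 3]{DL}.

In the first case the bicombing is preserved by all isometries. In general we
obtain equivariance together with a weaker form of convexity.

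\begin{Thm}\label{theo-equivariant}
Every injective space $X$ has a conical bicombing $\sigma$ consisting of
straight geodesics, such that $\sigma_{yx}(t)=\sigma_{xy}(1-t)$ and
$\sigma_{g(x)g(y)}=g\circ\sigma_{xy}$ for every isometry $g$ of $X$.
\end{Thm}

Theorem \ref{theo-main} has consequences in large scale geometry, where the
relevant injective hulls need not be proper. A geodesic Gromov hyperbolic
space is at finite Hausdorff distance from its injective hull
\cite[Proposition 1.3]{La}. The same holds for a hierarchically hyperbolic
space, after its metric is replaced by a suitable quasi-isometric one
\cite[Theorem A and Proposition 1.1]{HHP}. Hence we have

\begin{Cor}
Every geodesic Gromov hyperbolic space is roughly isometric to a complete
often convex space. Every hierarchically hyperbolic space, in particular the
mapping class group and the Teichm\"uller space of a surface of finite type,
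is quasi-isometric to a complete often convex space.
\end{Cor}

Some remarks on the method are in order. Earlier constructions improve all
geodesics of a bicombing simultaneously, by solving a discretized problem and
passing to a limit with the help of compactness (\cite{DL}, \cite{Bas}). The
discrete chains which we use go back to these papers and to \cite{AB}. We
differ from them in two respects. First, we add one geodesic at a time and
require it to be compatible with all geodesics chosen before. The discrete
solutions then form an injective space, by an argument modelled on the fixed
point theory of set-valued nonexpansive maps (\cite{Si}, \cite{KKM}). Second,
every solution on a fine grid restricts to a solution on a coarser one. This
allows us to replace compactness by an intersection theorem of Baillon
\cite{Bai}.

Two questions are not answered here. We do not decide whether every proper
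geodesic Ptolemy space is $\CAT(0)$, the main problem left open by \cite{FLS}
(see \cite{FS}). Nor do we know whether the bicombing in Theorem
\ref{theo-main} can always be made equivariant; our construction uses Zorn's
lemma.

Section \ref{sec-prel} collects the facts we need. Theorem \ref{theo-main} is
proved in Section \ref{sec-main}, Theorems \ref{theo-extension} and
\ref{theo-unique} in Section \ref{sec-extension}, and Theorem
\ref{theo-equivariant} in Section \ref{sec-equivariant}.

\section{Preliminaries}\label{sec-prel}

We write $|xy|$ for the distance between $x$ and $y$, and $B(x,r)$ for the
closed ball of radius $r$ about $x$. A geodesic is a map $c:[0,1]\to X$ with
$|c(s)c(t)|=|s-t|\cdot|c(0)c(1)|$ for all $s,t$. It may be constant. A
\emph{subsegment} of $c$ is a geodesic $c\circ\varphi$, where
$\varphi:[0,1]\to[0,1]$ is any affine map. In particular, a subsegment may
reverse the orientation.

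\medskip
{\bf Convex families:}
A geodesic is straight if and only if it is compatible with all constant
geodesics. The following properties are immediate from the definitions.
\begin{description}
\item[(C1)] Every geodesic is compatible with itself. If two geodesics are
compatible, then so is any subsegment of the first with any subsegment of the
second.
\item[(C2)] Compatible geodesics $\alpha,\beta$ satisfy
\[
|\alpha(t)\beta(t)|\;\le\;(1-t)\,|\alpha(0)\beta(0)|\;+\;t\,|\alpha(1)\beta(1)| .
\]
In particular, they coincide if they have the same initial point and the same
terminal point.
\item[(C3)] If a convex family contains a geodesic from $x$ to $y$ for all
$x,y\in X$, then it is the set of geodesics of a convex bicombing.
\end{description}

\medskip
{\bf Injective spaces:}
By \cite{AP}, a non-empty metric space is injective if and only if every
family of balls $B(x_\lambda,r_\lambda)$ with
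$|x_\lambda x_\mu|\le r_\lambda+r_\mu$ for all $\lambda,\mu$ has a common
point. We use injectivity only in this form, together with the following
known facts.
\begin{description}
\item[(I1)] Injective spaces are complete and geodesic. A product of
injective spaces of uniformly bounded diameter is injective with respect to
the supremum metric.
\item[(I2)] A decreasing sequence of non-empty injective subspaces of a
bounded metric space has non-empty intersection (Baillon \cite{Bai}).
\item[(I3)] Every group of isometries of a bounded injective space has a
fixed point \cite[Proposition 1.2]{La}.
\item[(I4)] Every metric space $X$ is a subspace of an injective space $E(X)$
such that
\[
|ex|\;=\;\sup_{z\in X}\big(|xz|-|ez|\big)
\]
for all $e\in E(X)$ and $x\in X$ (\cite{Is}, \cite[Section 3]{La}).
\end{description}

We need Baillon's theorem in the form of a statement about inverse limits.

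\begin{Lem}\label{lem-limit}
Let $K_1,K_2,\dots$ be non-empty injective spaces of uniformly bounded
diameter, and let $f_n:K_{n+1}\to K_n$ be $1$-Lipschitz maps. Then there are
points $k_n\in K_n$ with $f_n(k_{n+1})=k_n$ for all $n$.
\end{Lem}

\begin{proof}
Equip $\prod_n K_n$ with the supremum metric, and let $P_m$ be the set of
sequences $(k_n)$ with $f_n(k_{n+1})=k_n$ for all $n<m$. On $P_m$ the first
$m-1$ coordinates are $1$-Lipschitz functions of $k_m$. Hence the projection
$P_m\to\prod_{n\ge m}K_n$ is a bijective isometry, and $P_m$ is non-empty and
injective by (I1). The sets $P_m$ decrease, so they have a common point by
(I2).
\end{proof}

\section{Proof of Theorem \ref{theo-main}}\label{sec-main}

In this section $X$ is an injective space. In the first three subsections we
fix a convex family $\G$ in $X$ which contains all constant geodesics and all
subsegments of its members. We denote by $\cS$ the set of geodesics which are
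compatible with every member of $\G$. All geodesics in $\cS$ are straight. Our
aim is to join any two points by a geodesic in $\cS$.

\subsection{Midpoints relative to a convex family}

For $u,v\in X$ and $\alpha\in\G$ set
\[
R_\alpha(u,v)\;:=\;\tfrac12\big(|u\,\alpha(0)|+|v\,\alpha(1)|\big),
\]
and define
\[
M(u,v)\;:=\;\bigcap_{\alpha\in\G}B\big(\alpha(\tfrac12),R_\alpha(u,v)\big).
\]
The relation $w\in M(u,v)$ is closed in $(u,v,w)$. By (C1) and (C2), every
$c\in\cS$ satisfies
\begin{equation}\label{eq-midpoint}
c\big(\tfrac{s+t}{2}\big)\;\in\;M\big(c(s),c(t)\big)
\qquad\text{for all } s,t\in[0,1].
\end{equation}

\begin{Lem}\label{lem-midpoint}
Let $u,v\in X$. Consider a possibly empty family of points
$u_\lambda,v_\lambda\in X$ and $w_\lambda\in M(u_\lambda,v_\lambda)$, and of
numbers $r_\lambda$, such that
\[
\tfrac12\big(|uu_\lambda|+|vv_\lambda|\big)\;\le\; r_\lambda
\qquad\text{and}\qquad
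|w_\lambda w_\mu|\;\le\; r_\lambda+r_\mu
\]
for all $\lambda,\mu$. Then there is a point $w\in M(u,v)$ with
$|ww_\lambda|\le r_\lambda$ for all $\lambda$.
\end{Lem}

\begin{proof}
We check the intersection condition for the balls defining $M(u,v)$ together
with the balls $B(w_\lambda,r_\lambda)$. For two balls of the second kind it
holds by assumption. For $\alpha,\beta\in\G$, property (C2) and the triangle
inequality give
\[
|\alpha(\tfrac12)\beta(\tfrac12)|
\;\le\;\tfrac12\big(|\alpha(0)\beta(0)|+|\alpha(1)\beta(1)|\big)
\;\le\;R_\alpha(u,v)+R_\beta(u,v).
\]
Finally, $w_\lambda\in M(u_\lambda,v_\lambda)$ gives
\[
|w_\lambda\,\alpha(\tfrac12)|\;\le\;R_\alpha(u_\lambda,v_\lambda)
\;\le\;R_\alpha(u,v)+r_\lambda .
\]
Since $X$ is injective, all these balls have a common point.
\end{proof}

\subsection{Chains}

Let $N\ge2$. An \emph{$N$-chain} from $x$ to $y$ is a sequence
$p=(p_0,\dots,p_N)$ in $X$ with $p_0=x$, $p_N=y$ and
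\[
p_i\;\in\;M(p_{i-1},p_{i+1})\qquad\text{for } 0<i<N.
\]
The distance between two $N$-chains $p,p'$ is $\max_i|p_ip'_i|$.

\begin{Lem}\label{lem-chain}
Let $p$ be an $N$-chain from $x$ to $y$, and let $0\le i<j\le N$.
\begin{enumerate}
\item If $i+j$ is even, then $p_{(i+j)/2}\in M(p_i,p_j)$.
\item We have $|p_ip_j|\le\frac{j-i}{N}\,|xy|$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\alpha\in\G$. For $i\le k\le j$ put $t_k:=\frac{k-i}{j-i}$ and
$a_k:=|p_k\,\alpha(t_k)|$. If $i<k<j$, the subsegment of $\alpha$ from
$\alpha(t_{k-1})$ to $\alpha(t_{k+1})$ belongs to $\G$ and has midpoint
$\alpha(t_k)$. Therefore $2a_k\le a_{k-1}+a_{k+1}$. Thus the sequence $(a_k)$
is convex, and $2a_{(i+j)/2}\le a_i+a_j$ if $i+j$ is even. This proves (1).

Applied to constant geodesics, the same argument shows that
$k\mapsto|zp_k|$ is convex on $\{0,\dots,N\}$ for every $z\in X$. Taking
first $z=y$ and then $z=p_i$, we obtain
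\[
|p_iy|\;\le\;\tfrac{N-i}{N}\,|xy|
\qquad\text{and}\qquad
|p_ip_j|\;\le\;\tfrac{j-i}{N-i}\,|p_iy| ,
\]
which proves (2).
\end{proof}

The next lemma produces chains with given endpoints. It also allows us to
keep them close to other chains.

\begin{Lem}\label{lem-solve}
Let $x,y\in X$. Consider a possibly empty family of $N$-chains $q^\lambda$,
with arbitrary endpoints, and of affine functions
$r_\lambda:[0,1]\to[0,\infty)$, such that
\begin{equation}\label{eq-hyp}
|xq^\lambda_0|\le r_\lambda(0),\qquad
|yq^\lambda_N|\le r_\lambda(1),\qquad
|q^\lambda_iq^\mu_i|\le r_\lambda(\tfrac iN)+r_\mu(\tfrac iN)
\end{equation}
for all $\lambda,\mu,i$. Let $K$ be the set of $N$-chains $p$ from $x$ to $y$
with
\begin{equation}\label{eq-tube}
|p_iq^\lambda_i|\;\le\;r_\lambda(\tfrac iN)
\qquad\text{for all } \lambda \text{ and } i.
\end{equation}
Then $K$ is non-empty and injective.
\end{Lem}

\begin{proof}
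We construct sequences $p^k=(p^k_0,\dots,p^k_N)$, $k\ge0$, which start at
$x$, end at $y$, and satisfy (\ref{eq-tube}). The sequence $p^0$ exists by
(\ref{eq-hyp}) and the injectivity of $X$. Writing
$e^k_i:=|p^k_ip^{k+1}_i|$, we arrange that for $0<i<N$
\begin{align}
p^{k+1}_i\;&\in\;M(p^k_{i-1},p^k_{i+1})
&&\text{for } k\ge0,\label{eq-step}\\
e^k_i\;&\le\;\tfrac12\big(e^{k-1}_{i-1}+e^{k-1}_{i+1}\big)
&&\text{for } k\ge1.\label{eq-heat}
\end{align}

Suppose that $p^0,\dots,p^k$ are constructed, and let $0<i<N$. Put
$u:=p^k_{i-1}$ and $v:=p^k_{i+1}$. We apply Lemma \ref{lem-midpoint} to the
points $q^\lambda_i\in M(q^\lambda_{i-1},q^\lambda_{i+1})$ with the radii
$r_\lambda(\frac iN)$. This is allowed by (\ref{eq-hyp}), since
(\ref{eq-tube}) and the affinity of $r_\lambda$ give
\[
\tfrac12\big(|u\,q^\lambda_{i-1}|+|v\,q^\lambda_{i+1}|\big)
\;\le\;r_\lambda(\tfrac iN).
\]
If $k\ge1$, we add to this family the point
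$p^k_i\in M(p^{k-1}_{i-1},p^{k-1}_{i+1})$, with the right hand side of
(\ref{eq-heat}) as its radius. The first hypothesis of Lemma
\ref{lem-midpoint} holds for this point with equality. The second holds
because $p^k$ satisfies (\ref{eq-tube}). The lemma provides a point
$p^{k+1}_i$ satisfying (\ref{eq-tube}), (\ref{eq-step}) and, for $k\ge1$,
(\ref{eq-heat}).

We have $e^k_0=e^k_N=0$ for all $k$. Choose $A$ with
$e^0_i\le A\sin\frac{\pi i}{N}$ for all $i$. By induction, (\ref{eq-heat})
yields
\[
e^k_i\;\le\;A\,\big(\cos\tfrac\pi N\big)^k\,\sin\tfrac{\pi i}{N}.
\]
Since $X$ is complete, the sequences $p^k$ converge. Their limit is a chain
by (\ref{eq-step}), and it satisfies (\ref{eq-tube}). Hence $K$ is non-empty.

Now consider balls $B(\bar p^{\,\nu},s_\nu)$ in $K$ whose centres have mutual
distances at most $s_\nu+s_{\nu'}$. Add the chains $\bar p^{\,\nu}$, with the
constant functions $s_\nu$, to the family $(q^\lambda,r_\lambda)$. The
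enlarged family still satisfies (\ref{eq-hyp}), because each $\bar p^{\,\nu}$
runs from $x$ to $y$ and satisfies (\ref{eq-tube}). The first part of the
proof, applied to the enlarged family, gives a chain in $K$ which lies in all
the balls. Thus $K$ is injective.
\end{proof}

\subsection{From chains to geodesics}

All theorems of the Introduction will follow from

\begin{Pro}\label{prop-main}
Let $x,y\in X$. Consider a possibly empty family of geodesics
$c_\lambda\in\cS$ and of affine functions $r_\lambda:[0,1]\to[0,\infty)$,
such that
\[
|x\,c_\lambda(0)|\le r_\lambda(0),\qquad
|y\,c_\lambda(1)|\le r_\lambda(1),\qquad
|c_\lambda(t)c_\mu(t)|\le r_\lambda(t)+r_\mu(t)
\]
for all $\lambda,\mu,t$. Then there is a geodesic $c\in\cS$ from $x$ to $y$
with $|c(t)c_\lambda(t)|\le r_\lambda(t)$ for all $\lambda$ and $t$.
\end{Pro}

\begin{proof}
Let $n\ge1$ and $N=2^n$. By (\ref{eq-midpoint}), the points
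$q^\lambda_i:=c_\lambda(i/N)$ form $N$-chains, and these satisfy
(\ref{eq-hyp}). Let $K_n$ be the non-empty injective space given by Lemma
\ref{lem-solve}. By Lemma \ref{lem-chain}(2), its diameter is at most
$2|xy|$. By Lemma \ref{lem-chain}(1), deleting the entries of odd index
defines a map $f_n:K_{n+1}\to K_n$, and this map is $1$-Lipschitz.

Lemma \ref{lem-limit} gives chains $p^{(n)}\in K_n$ with
$p^{(n)}_i=p^{(n+1)}_{2i}$ for all $n$ and $i$. Therefore
\[
c(i/2^n)\;:=\;p^{(n)}_i
\]
is well defined on the dyadic rationals of $[0,1]$. By Lemma
\ref{lem-chain}(2) this map is $|xy|$-Lipschitz. It extends to an
$|xy|$-Lipschitz curve $c:[0,1]\to X$ from $x$ to $y$, and such a curve is a
geodesic. The inequalities $|c(t)c_\lambda(t)|\le r_\lambda(t)$ hold for
dyadic $t$, hence for all $t$.

It remains to show that $c\in\cS$. By Lemma \ref{lem-chain}(1), the relation
(\ref{eq-midpoint}) holds for $c$ whenever $s<t$ are dyadic. Since it is a
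closed relation, it holds for all $s\le t$. Let $\beta\in\G$ and let
$(s,s'),(t,t')\in[0,1]^2$, labelled so that $s\le t$. The subsegment
$\tau\mapsto\beta((1-\tau)s'+\tau t')$ belongs to $\G$. Hence
(\ref{eq-midpoint}) gives
\[
\big|c\big(\tfrac{s+t}{2}\big)\,\beta\big(\tfrac{s'+t'}{2}\big)\big|
\;\le\;\tfrac12\big(|c(s)\beta(s')|+|c(t)\beta(t')|\big).
\]
Thus the continuous function $(s,s')\mapsto|c(s)\beta(s')|$ is midpoint
convex, and therefore convex.
\end{proof}

\subsection{Maximal convex families}

Theorem \ref{theo-main} is the case $\G_0=\emptyset$ of the following result.

\begin{Thm}\label{theo-maximal}
Every convex family $\G_0$ in an injective space $X$ is contained in the set
of geodesics of a convex bicombing on $X$.
\end{Thm}

\begin{proof}
The union of a totally ordered collection of convex families is a convex
family. By Zorn's lemma, $\G_0$ is contained in a maximal convex family $\G$.

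By maximality, $\G$ contains every straight geodesic which is compatible with
all its members. In particular it contains all constant geodesics and, by
(C1), all subsegments of its members. So the preceding subsections apply to
$\G$, and maximality gives $\cS\subset\G$. Proposition \ref{prop-main},
applied to the empty family, shows that $\cS$ contains a geodesic from $x$ to
$y$ for all $x,y\in X$. Now (C3) finishes the proof.
\end{proof}

\section{Proof of Theorems \ref{theo-extension} and \ref{theo-unique}}
\label{sec-extension}

{\bf Proof of Theorem \ref{theo-extension}:}
We first recall from \cite[Section 3]{DL} why a straight geodesic $\alpha$ in
$X$ remains straight in $E(X)$. For $e\in E(X)$, property (I4) gives
\[
|e\,\alpha(t)|\;=\;\sup_{z\in X}\big(|\alpha(t)z|-|ez|\big),
\]
which is a supremum of convex functions of $t$. Compatibility of two
geodesics does not depend on the ambient space. Hence $\G$ is a convex family
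in $E(X)$, and Theorem \ref{theo-maximal} applies.
\hfill$\Box$

\medskip
For the rest of the paper we use Proposition \ref{prop-main} with $\G$ equal
to the family of constant geodesics. Then $\cS$ is the set of all straight
geodesics.

\medskip
{\bf Proof of Theorem \ref{theo-unique}:}
Let $\cS(x,y)$ be the set of straight geodesics from $x$ to $y$. Proposition
\ref{prop-main} for the empty family shows that it is non-empty. For
geodesics $c_\lambda\in\cS(x,y)$ and constant functions $r_\lambda$, the
proposition says that $\cS(x,y)$ is injective.

The geodesics of a convex bicombing are straight. So if every $\cS(x,y)$ is a
point, there is at most one convex bicombing, and there is one by Theorem
\ref{theo-main}.

Otherwise some $\cS(x,y)$ contains two points. Being a geodesic space, it
then contains at least $2^{\aleph_0}$ points. Each $c\in\cS(x,y)$ forms a
convex family by (C1). By Theorem \ref{theo-maximal} there is a convex
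bicombing $\gamma$ with $\gamma_{xy}=c$, and different geodesics $c$ give
different bicombings.
\hfill$\Box$

\section{Proof of Theorem \ref{theo-equivariant}}\label{sec-equivariant}

We may assume that $X$ is not a point. For pairs $P=(x,y)$ and $Q=(x',y')$ in
$X\times X$ put
\[
\ell_P\;:=\;|xy|
\qquad\text{and}\qquad
\rho_{PQ}(t)\;:=\;(1-t)\,|xx'|+t\,|yy'| .
\]
The functions $\rho_{PQ}$ are affine in $t$, symmetric in $P$ and $Q$, and
satisfy $\rho_{QR}\le\rho_{PQ}+\rho_{PR}$.

Let $\Sigma$ be the set of all conical bicombings on $X$ which consist of
straight geodesics. It is non-empty by Theorem \ref{theo-main} and (C2). We
define a metric on $\Sigma$ by
\[
D(\sigma,\tau)\;:=\;\sup\Big\{\,\frac{|\sigma_P(t)\,\tau_P(t)|}{\ell_P}
\;\Big|\;\ell_P>0,\ t\in[0,1]\Big\}.
\]
Two geodesics from $x$ to $y$ are at distance at most $|xy|$ at every time,
so $D\le1$.

\begin{Lem}\label{lem-sigma}
The space $(\Sigma,D)$ is injective.
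\end{Lem}

\begin{proof}
Let $\sigma^\lambda\in\Sigma$ and $r_\lambda\ge0$ satisfy
$D(\sigma^\lambda,\sigma^\mu)\le r_\lambda+r_\mu$. For all pairs $Q,R$ we
have
\begin{equation}\label{eq-cross}
|\sigma^\lambda_Q(t)\,\sigma^\mu_R(t)|
\;\le\;\rho_{QR}(t)+r_\lambda\ell_Q+r_\mu\ell_R .
\end{equation}
Indeed, by symmetry we may assume $\ell_Q\le\ell_R$. Then (\ref{eq-cross})
follows from the inequality
$|\sigma^\lambda_Q(t)\sigma^\mu_Q(t)|\le(r_\lambda+r_\mu)\ell_Q$ and from
(\ref{eq-conical}) for $\sigma^\mu$.

Well-order $X\times X$. By transfinite induction we choose, for each
$P=(x,y)$, a straight geodesic $\tau_P$ from $x$ to $y$ such that for all $t$
\begin{align}
|\tau_P(t)\,\sigma^\lambda_Q(t)|\;&\le\;\rho_{PQ}(t)+r_\lambda\ell_Q
&&\text{for all } \lambda \text{ and } Q,\label{eq-near}\\
|\tau_P(t)\,\tau_R(t)|\;&\le\;\rho_{PR}(t)
&&\text{for all } R<P.\label{eq-earlier}
\end{align}
To find $\tau_P$, apply Proposition \ref{prop-main} to the geodesics
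$\sigma^\lambda_Q$ and $\tau_R$, $R<P$, with the right hand sides of
(\ref{eq-near}) and (\ref{eq-earlier}) as radii. The conditions at the
endpoints hold by the definition of $\rho$. The pairwise conditions follow
from the triangle inequality for $\rho$, combined with
\begin{itemize}
\item inequality (\ref{eq-cross}), for two geodesics of the first kind;
\item inequality (\ref{eq-near}) for $\tau_R$, for one geodesic of each kind;
\item inequality (\ref{eq-earlier}) for the later of the two, for two
geodesics of the second kind.
\end{itemize}

By (\ref{eq-earlier}) the resulting bicombing $\tau$ is conical, so
$\tau\in\Sigma$. Taking $Q=P$ in (\ref{eq-near}) gives
$D(\tau,\sigma^\lambda)\le r_\lambda$ for all $\lambda$.
\end{proof}

An isometry $g$ of $X$ acts on $\Sigma$ by
$(g\sigma)_{xy}:=g\circ\sigma_{g^{-1}(x)g^{-1}(y)}$. The reversal
$\sigma\mapsto\bar\sigma$, given by $\bar\sigma_{xy}(t):=\sigma_{yx}(1-t)$,
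acts on $\Sigma$ as well. All these maps are isometries of the bounded
injective space $(\Sigma,D)$. By (I3), the group they generate fixes some
$\sigma\in\Sigma$, and this is the required bicombing.
\hfill$\Box$

\end{document}
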